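\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\W}{\mathcal W}
\newcommand{\1}{{\bf 1}}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\ep{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{Int}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title[Combustion fronts in random flows]{Homogenization and enhancement of combustion fronts in random incompressible flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the reaction-diffusion equation of premixed combustion in a bounded, incompressible, stationary ergodic flow. The flow has arbitrary amplitude and a mean smaller than the laminar flame speed. The reaction is of ignition or monostable type, with no KPP condition. We prove, in every dimension, that localized flames which survive spread with a deterministic convex shape. If this shape has no corners, as in isotropic media, then planar fronts have deterministic speeds and convex sets evolve by Huygens' principle. For homogeneous ignition reactions we also determine the directions in which the flow accelerates the flame. The passage times need not be finite, and no bound on the width of the front is available. We treat the first difficulty with the method of Cardaliaguet and Souganidis for the $G$-equation, and the second by showing that preheating far ahead of the front is incompatible with its speed.
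\end{abstract}

\maketitle

\section{Introduction}

This paper is about the long time behavior of the solutions $0\le u\le 1$ of
\begin{equation}\label{eq}
u_t+V(x,\omega)\cdot Du=\Delta u+f(x,u,\omega)\quad\text{in }\R^N\times(0,\infty),
\end{equation}
and about the limit, as $\ep\to0$, of its hyperbolic rescaling
\begin{equation}\label{eqep}
u^\ep_t+V(\tfrac x\ep,\omega)\cdot Du^\ep=\ep\Delta u^\ep+\tfrac1\ep f(\tfrac x\ep,u^\ep,\omega).
\end{equation}
The coefficients are stationary and ergodic, $V$ is bounded and divergence free, and the reaction $f\geq0$ vanishes at $u=0$ and $u=1$. The hypotheses are listed in Section~\ref{sec:prelim}.

Equation \eqref{eq} is the standard thermo-diffusive model of a premixed flame in a prescribed flow. The unknown is the normalized temperature, equal to $0$ in the fresh gas and to $1$ in the burnt gas. A basic question of turbulent combustion is whether such a flame has a well defined speed and whether this speed exceeds the laminar one; see \cite{X2,XYR}. The reactions of combustion theory either vanish below an ignition temperature or, like $(1-u)e^{-E/u}$, are flat at $u=0$. Unlike KPP reactions, they cannot be analyzed by linearizing at $0$. To our knowledge, for these reactions and $N\ge2$, the existence of a spreading speed in a general stationary ergodic flow has remained open.

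There are two obstacles. First, a strong flow can extinguish a flame or blow it downstream. The time needed to burn from one place to another may therefore be infinite, and the subadditive ergodic theorem does not apply to it. Second, there is no estimate for the width of the front. Knowing where the gas is fully burnt does not tell us that it is cold elsewhere.

The first obstacle also occurs for the $G$-equation, where Cardaliaguet and Souganidis \cite{CS} removed it. They derived a reachability estimate from incompressibility and the isoperimetric inequality, and then used the subadditive theorem along a random sequence which stays close to a ray. We carry this idea over to \eqref{eq}. For the second obstacle we compare the speeds of the flame in gases preheated to different temperatures.

Our first result (Theorem~\ref{thm:shape}) gives a deterministic compact convex set $\W$ such that, almost surely, every localized flame which survives satisfies $u(t\,\cdot,t)\to\1_\W$ in $L^1(\R^N)$. The second (Theorem~\ref{thm:hom}) identifies the limit of \eqref{eqep} for planar and convex initial sets when $\W$ has no corners. The third (Theorem~\ref{thm:enh}) says that, for a homogeneous ignition reaction, the flow strictly increases the speed in a direction $e$ unless $V\cdot e$ is constant. Thus an ignition flame in a nonzero isotropic flow has a deterministic turbulent speed, strictly larger than the laminar one.

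For periodic flows the existence of front speeds and spreading shapes is classical; see Xin \cite{X1}, Berestycki and Hamel \cite{BH} and Rossi \cite{Ro}. Enhancement is studied in \cite{BHN} for KPP reactions and in \cite{HPS,KR} for more general ones. KPP fronts in random media were treated by G\"artner and Freidlin \cite{GF}, Lions and Souganidis \cite{LS} and, in incompressible flows, Nolen and Xin \cite{NX}. For random ignition reactions, one-dimensional fronts were constructed by Nolen and Ryzhik \cite{NR} and Zlato\v s \cite{Z1}. The closest work to ours is that of Lin and Zlato\v s \cite{LZ}. They obtained the shape for $V=0$ and $N\le3$, and homogenization when it has no corners. For more general equations their results assume that the two obstacles above are absent. Zhang and Zlato\v s \cite{ZZ}, also with $V=0$, removed the condition on corners under finite range of dependence. As far as we know, Theorem~\ref{thm:shape} is new for $N\geq4$ even when $V=0$.

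Section~\ref{sec:prelim} contains the assumptions, the statements and some technical facts. In Section~\ref{sec:review} we compare the problem with those of \cite{LZ} and \cite{CS} and outline the proof. The reachability estimate is proved in Section~\ref{sec:reach}, and the time constants are constructed in Section~\ref{sec:time}. Section~\ref{sec:hom} is devoted to the first two theorems and Section~\ref{sec:enh} to the third.

\section{Preliminaries, assumptions and results}\label{sec:prelim}

\subsection{Notation and conventions}
Throughout, $N\ge2$. The closed ball of center $x$ and radius $r$ is $B(x,r)$, and $B_r=B(0,r)$. We write $|S|$ for the Lebesgue measure of $S$ and $\1_S$ for its indicator function. The positive constants $C$ and $c$ may change between lines. We usually omit $\omega$.

Solutions of \eqref{eq} take values in $[0,1]$, are classical for $t>0$, and attain their measurable initial data in $L^1_{\rm loc}$. They obey the comparison principle. A few events below are defined with quantifiers over points of $\R^N$. By the projection theorem they are measurable for the completed probability, and we replace them by measurable subsets of the same probability.

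\subsection{Assumptions and results}
Let $(\Omega,\mathcal F,\P)$ carry a jointly measurable group $(\tau_x)_{x\in\R^N}$ of measure preserving maps, and suppose that
\begin{equation}\label{a1}
(\tau_x)_{x\in\R^N}\text{ is ergodic}.
\end{equation}
A measurable function $F$ is stationary if $F(x+y,\omega)=F(x,\tau_y\omega)$. For $E\subset\Omega$ we set $E(\omega)=\{x:\tau_x\omega\in E\}$. We assume that
\begin{equation}\label{a2}
\begin{cases}
V\text{ is stationary, bounded and locally Lipschitz in }x,\\
\dv V=0,
\end{cases}
\end{equation}
and we write $\|V\|=\sup|V|$ and $\bar V=\E[V]$.

Let $\theta\in[0,1)$, and let $f_0$ be a Lipschitz function on $[0,1]$ which is positive on $(\theta,1)$ and zero elsewhere. The reaction satisfies
\begin{equation}\label{a3}
\begin{cases}
f\text{ is stationary, locally Lipschitz in $(x,u)$ and $L$-Lipschitz in }u,\\
f(x,0,\omega)=f(x,1,\omega)=0\quad\text{and}\quad f(x,u,\omega)\ge f_0(u).
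\end{cases}
\end{equation}
The main example is $f=f_0$. It is of ignition type if $\theta>0$ and monostable if $\theta=0$.

If $\theta>0$, the laminar speed $c_*>0$ is the unique number for which
\begin{equation}\label{wave}
\phi''+c_*\phi'+f_0(\phi)=0,\qquad \phi(-\infty)=1,\quad\phi(+\infty)=0
\end{equation}
has a solution; one has $\phi'<0$ and $\phi'(\pm\infty)=0$ (see \cite{AW,BN}). If $\theta=0$, we let $c_*$ be the supremum of the speeds of the ignition minorants of $f_0$. This is the minimal speed of the fronts of $f_0$ (see \cite{BN}). The only restriction on the size of the flow is
\begin{equation}\label{a4}
|\bar V|<c_*.
\end{equation}
It holds for every flow of mean zero.

Finally, when $\theta>0$ we assume that, for some $\sigma\in(\theta,1)$ and all $x$ and $\omega$,
\begin{equation}\label{a5}
u\mapsto f(x,u,\omega)/(\sigma-u)\ \text{ is nondecreasing on }[0,\sigma).
\end{equation}
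This is true if $f$ is nondecreasing in $u$ on $[0,\sigma]$. It is also true if $f=(1-u)k(x,u,\omega)$ with a rate $k$ nondecreasing in $u$. When $\theta=0$ we do not require \eqref{a5}, and $\sigma\in(0,1)$ is arbitrary. These assumptions are in force in the whole paper. We set
$$\sigma_+=(1+\sigma)/2\quad\text{and}\quad M=N+\sqrt N\|V\|+L.$$

\begin{thm}[Asymptotic shape]\label{thm:shape}
There exist a deterministic compact convex set $\W\supset B(\bar V,c_*)$ and a set $\Omega_0$ of full probability such that, for $\omega\in\Omega_0$, the solutions of \eqref{eq} have the following properties.

(i) For each $s\in(\theta,1)$ there is $\rho=\rho(s,\omega)$ such that, if $u(\cdot,0)\ge s$ on $B_\rho$, then $u(\cdot,t)\to1$ locally uniformly as $t\to\infty$.

(ii) If $u(\cdot,0)$ has compact support and $u(\cdot,t)\to1$ locally uniformly, then, as $t\to\infty$,
$$u(t\,\cdot,t)\to\1_\W\quad\text{in $L^1(\R^N)$ and locally uniformly in }\Int\W.$$
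\end{thm}

Let $h(e)=\max_{z\in\W}z\cdot e$. We call a unit vector $e$ \emph{regular} if it is the only outer unit normal of $\W$ at some boundary point. All unit vectors are regular if $\partial\W$ is of class $C^1$.

\begin{thm}[Homogenization]\label{thm:hom}
Let $\omega\in\Omega_0$, $s\in(\theta,1)$, and let $A\neq\emptyset$ be open and convex. Suppose that $A$ is a half-space with regular outer normal, or that all unit vectors are regular. Then, for each $t>0$ and as $\ep\to0$, the solution of \eqref{eqep} with $u^\ep(\cdot,0)=s\1_A$ satisfies
$$u^\ep(\cdot,t)\to\1_{A+t\W}\quad\text{in $L^1_{\rm loc}(\R^N)$ and locally uniformly in }A+t\W.$$
\end{thm}

\begin{thm}[Enhancement]\label{thm:enh}
Let $f=f_0$ and $\theta>0$. For each unit vector $e$ we have $h(e)\geq c_*+\bar V\cdot e$. Equality holds if and only if, almost surely, $V\cdot e=\bar V\cdot e$ in $\R^N$.
\end{thm}

By Theorem~\ref{thm:shape}, $\W$ depends only on the law of $(V,f)$. If this law is invariant under rotations, then $\W=B_{c_T}$ for some $c_T\ge c_*$, and all planar fronts move with speed $c_T$. In the setting of Theorem~\ref{thm:enh}, $c_T>c_*$ unless $V\equiv0$.

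We point out what is not claimed. Ahead of the front the convergence is in $L^1$, whereas in \cite{LZ} it is locally uniform. We do not treat planar fronts in nonregular directions, nonconvex sets $A$, or the value $s=1$ in Theorem~\ref{thm:hom}. Bistable reactions are also excluded; for them even a periodic flow can reverse the direction of propagation \cite{DX}.

\subsection{Some technical facts}
We use the ergodic theorem in the following form (see \cite[Chapter 7]{JKO}). If $F$ is bounded and stationary, then, almost surely,
\begin{equation}\label{erg}
F(r\,\cdot,\omega)\rightharpoonup\E[F]\quad\text{weakly-$*$ in $L^\infty(\R^N)$ as }r\to\infty.
\end{equation}
In particular, if $\P[E]>0$, then, almost surely,
\begin{equation}\label{gaps}
\sup_{x\in B_r}\dist(x,E(\omega))=o(r).
\end{equation}

If $u$ solves \eqref{eq}, $w=1-u$ and $\Phi$ is of class $C^2$, then, since $\dv V=0$,
\begin{equation}\label{id}
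\partial_t\Phi(w)+\dv(V\Phi(w))-\Delta\Phi(w)=-\Phi''(w)|Dw|^2-\Phi'(w)f(x,u).
\end{equation}
To a convex nondecreasing $\Phi$ we associate
\begin{equation}\label{G}
G(w)=2\int_0^w\sqrt{\Phi'(s)\Phi''(s)f_0(1-s)}\,ds.
\end{equation}
The right-hand side of \eqref{id} is then at most $-|DG(w)|$.

\begin{lem}\label{lem:basic}
Let $u$ and $v$ solve \eqref{eq}. If $v(\cdot,0)\le u(\cdot,0)$ on $B(x,\rho)$, then
\begin{equation}\label{loc}
v(x,t)\le u(x,t)+2Ne^{Mt-\rho}.
\end{equation}
Moreover, with $C$ depending only on $N$, $\|V\|$ and $L$,
\begin{equation}\label{reg}
|Du(x,t)|\le C\quad\text{and}\quad|u(x,t)-u(x,t')|\le C|t-t'|^{1/2}\quad\text{for }t,t'\ge1,
\end{equation}
and, for $\rho\ge1$ and $0\le t_1\le t_2$,
\begin{equation}\label{energy}
\int_{t_1}^{t_2}\!\!\int_{B(x,\rho)}\big(|Du|^2+f\big)\le C\big(\rho^N+(t_2-t_1)\rho^{N-1}\big).
\end{equation}
\end{lem}

\begin{proof}
The difference $z=v-u$ solves $z_t+V\cdot Dz=\Delta z+kz$ with $|k|\le L$. The function
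$$(y,t)\mapsto e^{Mt-\rho}\sum_{i=1}^N2\cosh\big(\sqrt N(y_i-x_i)\big)$$
is a positive supersolution, and at $t=0$ it is at least $1$ outside $B(x,\rho)$. This gives \eqref{loc}. The bounds \eqref{reg} follow from the interior $W^{2,1}_p$ estimates. For \eqref{energy}, take $\Phi(w)=w+w^2/2$ in \eqref{id} and integrate against a cutoff function which equals $1$ on $B(x,\rho)$ and vanishes outside $B(x,2\rho)$.
\end{proof}

The next fact is the half that we need of the variational formula for $c_*$ of Benguria and Depassier \cite{BD}.

\begin{lem}\label{lem:BD}
For each $\lambda\in(0,c_*)$ there is a convex nondecreasing $\Phi\in C^2([0,1])$, vanishing near $0$, such that $G(1)>\lambda\Phi(1)$.
\end{lem}

\begin{proof}
Since $G$ increases with $f_0$, the definition of $c_*$ reduces the claim to the case $\theta>0$. Define $p$ on $(0,1)$ by $p(\phi)=-\phi'$. Then $p>0$, $p(0+)=p(1-)=0$ and $p'=c_*-f_0/p$. The function
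\begin{equation}\label{g}
g(u)=\exp\Big(-\int_0^uf_0\,p^{-2}\Big)
\end{equation}
belongs to $C^1([0,1))$ and satisfies
\begin{equation}\label{gid}
2\sqrt{g|g'|f_0}=2gf_0/p=c_*g-(gp)'.
\end{equation}
Also $(\log(g/p))'=-c_*/p<0$, so that $g(1-)=0$.

Let $\zeta_k\geq0$ be continuous, vanish near $1$ and increase to $\1_{[0,1)}$. Put $g_k(u)=\int_u^1\zeta_k|g'|$ and $\Phi_k(w)=\int_0^wg_k(1-s)\,ds$, and let $G_k$ be given by \eqref{G}. Monotone convergence and \eqref{gid} yield $\Phi_k(1)\to\int_0^1g$ and $G_k(1)\to c_*\int_0^1g$.
\end{proof}

\section{Review of previous results and the strategy}\label{sec:review}

When $V=0$ there is a radius $R$ such that the datum $\sigma\1_{B(x,R)}$ spreads at a positive speed, uniformly in $x$ and $\omega$. The time it needs to reproduce itself around another point is subadditive and grows at most linearly, so Kingman's theorem locates the burnt region. This is the starting point of \cite{LZ}. That the gas is cold outside the burnt region then follows from Zlato\v s' bound \cite{Z2} on the width of the front. This bound holds for $N\le3$ and can fail for $N\geq4$.

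Neither ingredient is available in a strong flow. Flames can be quenched \cite{CKR}. In addition, a mean zero ergodic flow may equal a large constant vector on arbitrarily large regions, as in the shear flows of \cite[Section 3]{CS}, and there the flame cannot move upstream.

In \cite{CS} the absence of a uniform spreading speed is overcome as follows. An incompressible flow does not change volumes, so, by the isoperimetric inequality, the sets reachable forward and backward in time $t$ have volume of order $t^N$. They must therefore meet every set of density close to one. This yields a bound on the travel time which is linear but has a random, possibly nonintegrable, constant. The subadditive theorem is then applied along a random sequence, close to a ray, on which the travel time is integrable.

For \eqref{eq} the cold gas plays the part of the backward reachable set. By \eqref{id} and the isoperimetric inequality, a cold region of volume $m$ burns in a time of order $m^{1/N}$, whatever the flow does. It is thus enough to show that a large hot ball expands up to a set of small density, and this follows from \eqref{id} and the ergodic theorem. Bounds on burning rates which combine reaction and dissipation in this way go back to \cite{CKOR,KR}. For the random sequence we take the successive points of a ray from which a flame of fixed size spreads. It replaces the randomly controlled trajectory of \cite{CS}. Such return times were used in percolation by Garet and Marchand \cite{GM}.

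The last step has no counterpart for the $G$-equation. We construct a time constant $q_b$ for each background temperature $b$. Suppose that the flame warms by some $\delta>0$ a set of positive density far ahead of it. It later crosses this set at the rate that corresponds to the warmer gas. Since its arrival time is already known, the time constant cannot have decreased. By \eqref{a5} a comparable warming occurs over every background $b\le\theta$, so the argument can be repeated. After finitely many steps the background exceeds $\theta$. There the gas ignites by itself and $q_b=0$, which is a contradiction.

\section{A reachability estimate}\label{sec:reach}

Set $\Lambda=4/(c_*-|\bar V|)$. The aim of this section is the following estimate.

\begin{thm}\label{thm:reach}
Almost surely there is $R_0(\omega)<\infty$ such that, if $R\ge R_0(\omega)$ and $u(\cdot,0)\ge\sigma$ on $B_R$, then
\begin{equation}\label{reach}
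u(x,t)\ge\sigma_+\quad\text{whenever}\quad t\ge\Lambda(R+|x|).
\end{equation}
\end{thm}

We have no information on the moments of $R_0$. The proof rests on two lemmas. The first is deterministic and is the analogue of the volume estimate of \cite{CS}.

\begin{lem}\label{lem:cold}
Let $s\in(\theta,1)$ and $s'\in(0,1)$. There is a deterministic $C_1=C_1(s,s')$ with the following property. If $u$ solves \eqref{eq} and
$$m=|\{y\in B(x,\rho):u(y,0)<s\}|,$$
then $u(x,t)\ge s'$ whenever $C_1(1+m^{1/N})\le t\le(\rho-C_1)/M$.
\end{lem}

\begin{proof}
Let $\tilde u$ be the solution with initial datum $u(\cdot,0)$ in $B(x,\rho)$ and $1$ outside, and let $w=1-\tilde u$. Take $\Phi(w)=(w-1+s)_+^3$ and fix $w_1\in(1-s,1-\theta)$. By \eqref{loc}, applied to the solutions $1$ and $\tilde u$, the functions $\Phi(w)$ and $G(w)$ have bounded support, locally uniformly in time. Hence $Y(t)=\int\Phi(w)\,dy$ satisfies $Y(0)\le m$ and, by \eqref{id},
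$$Y'\le-\frac12\int|DG(w)|-\frac12\int\Phi'(w)f_0(1-w).$$
Since $G(w_1)>0$, the isoperimetric inequality, in the form $\|G(w)\|_{N/(N-1)}\le C\|DG(w)\|_1$, gives
$$\int|DG(w)|\ge c\,|\{w>w_1\}|^{1-1/N}.$$
On $[0,w_1]$ we have $\Phi'(w)f_0(1-w)\ge c\,\Phi(w)$. Since
$Y\le|\{w>w_1\}|+\int_{\{w\le w_1\}}\Phi(w)$, it follows that
$$Y'\le-c\min\{Y,Y^{1-1/N}\}.$$

Thus, for any $\gamma>0$, we have $Y(t_1)\le\gamma$ at some time $1\le t_1\le C_\gamma(1+m^{1/N})$. If $\gamma$ is small, the gradient bound \eqref{reg} forces $w(\cdot,t_1)\le w_1$ everywhere, that is, $\tilde u(\cdot,t_1)\geq1-w_1>\theta$. Comparison with the ordinary differential equation $\dot z=f_0(z)$ gives $\tilde u\ge(1+s')/2$ for $t\ge t_1+C$. Finally, $u(x,t)\ge\tilde u(x,t)-2Ne^{Mt-\rho}$ by \eqref{loc}.
\end{proof}

We will often use the case $m=0$:
\begin{equation}\label{up}
u(\cdot,0)\ge s\ \text{ on }B(x,(M+1)C_1)\quad\Longrightarrow\quad u(x,C_1)\ge s'.
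\end{equation}

The second lemma says that large hot balls expand at least at the laminar speed.

\begin{lem}\label{lem:expand}
Almost surely the following holds. If $r_n\to\infty$ and $u_n$ are solutions with $u_n(\cdot,0)\ge\sigma$ on $B_{r_n}$, then $u_n(r_nx,r_nt)\to1$ locally uniformly in
$$\{(x,t):t>0,\ |x-t\bar V|<1+c_*t\}.$$
\end{lem}

\begin{proof}
Let $V_\ell(x)$ be the average of $V$ over $B(x,\ell)$. By \eqref{erg}, $\E|V_\ell-\bar V|\to0$ as $\ell\to\infty$. We fix $\omega$ such that \eqref{erg} holds for $|V_\ell-\bar V|$ and all integers $\ell\geq1$.

\emph{Step 1: The test functions.} Fix $\lambda\in(0,c_*)$, $\delta\in(0,1/4)$ and $T>0$. Take $\Phi$ from Lemma~\ref{lem:BD}, vanishing on $[0,w_0]$ with $w_0>0$. Since $G(1-\theta)=G(1)$, there is $w_1\in(w_0,1-\theta)$ with $G(w_1)>\lambda\Phi(1)$. In particular $\Phi(w_1)>0$. Both $\Phi$ and $G$ vanish on $[0,w_0]$. The function $f_0(1-w)$ has a positive minimum on $[w_0,w_1]$, and $\lambda\Phi\le G\le C\Phi$ on $[w_1,1]$. Hence, on $[0,1]$,
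\begin{equation}\label{PhiG}
\lambda\Phi(w)\le G(w)+Cf_0(1-w)\quad\text{and}\quad G(w)\le C\Phi(w)+Cf_0(1-w).
\end{equation}

Let $\eta$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1-2\delta]$ and to $0$ on $[1-\delta,\infty)$. With $z=x-t\bar V$, set
$$\psi(x,t)=\eta(|z|-\lambda t)\quad\text{and}\quad\xi(x,t)=z/\max\{|z|,1/2\}.$$
Then $|\xi|\le1$, $|\dv\xi|\le2N$, $|D\psi|=-\xi\cdot D\psi$ and $\psi_t+\bar V\cdot D\psi=\lambda|D\psi|$.

\emph{Step 2: Expansion in measure.} Put $C_1=C_1(\sigma,1-w_0)$ and
$$W_n(x,t)=1-u_n(r_nx,r_nt+C_1),\qquad Y_n(t)=\int\psi\,\Phi(W_n)\,dx.$$
By \eqref{up}, $Y_n(0)=0$ for large $n$. Let $K$ be a ball containing the support of $\psi(\cdot,t)$ for all $t\le T$. Rescaling \eqref{energy} gives
\begin{equation}\label{energy2}
\int_0^T\!\!\int_Kf_0(1-W_n)\le Cr_n^{-1}\quad\text{and}\quad\int_0^T\!\!\int_K|DW_n|\le Cr_n^{1/2}.
\end{equation}
Rescaling \eqref{id} gives
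$$Y_n'\le\lambda\int\Phi(W_n)|D\psi|-\int\psi|DG(W_n)|+|I_n(t)|+Cr_n^{-1},$$
where
$$I_n(t)=\int(V(r_nx)-\bar V)\cdot F_n\,dx\quad\text{and}\quad F_n=\Phi(W_n)D\psi.$$
An integration by parts yields
$$\int G(W_n)|D\psi|=\int\psi\dv(G(W_n)\xi)\le\int\psi|DG(W_n)|+2N\int\psi\,G(W_n).$$
Using both inequalities in \eqref{PhiG}, we arrive at
\begin{equation}\label{gron}
Y_n'\le CY_n+C\int_Kf_0(1-W_n)+|I_n(t)|+Cr_n^{-1}.
\end{equation}

To estimate $I_n$, write $V-\bar V=(V-V_\ell)+(V_\ell-\bar V)$ and, in the first term, transfer the average from $V$ to $F_n$. By \eqref{energy2},
\begin{align*}
\int_0^T|I_n|\,dt&\le\|V\|\frac\ell{r_n}\int_0^T\!\!\int|DF_n|+C\int_K|V_\ell(r_nx)-\bar V|\,dx\\
&\le C\ell r_n^{-1/2}+C\int_K|V_\ell(r_nx)-\bar V|\,dx.
\end{align*}
Letting $n\to\infty$ and then $\ell\to\infty$ shows that the left-hand side tends to $0$. Gronwall's inequality in \eqref{gron} now gives $\sup_{[0,T]}Y_n\to0$.

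\emph{Step 3: Uniform expansion.} Let $(x,t)$ range over a compact subset of $\{0<t<T,\ |z|<1-2\delta+\lambda t\}$. There is $\kappa>0$ such that $t'=t-\kappa/(2M)$ is positive and $\psi(\cdot,t')=1$ on $B(x,\kappa)$. By Step 2,
$$|\{y\in B(r_nx,\kappa r_n):u_n(y,r_nt'+C_1)<1-w_1\}|=o(r_n^N),$$
uniformly in $(x,t)$. Lemma~\ref{lem:cold}, with $s=1-w_1$, $\rho=\kappa r_n$ and any $s'<1$, gives $u_n(r_nx,r_nt)\ge s'$ for large $n$. Since $\lambda$, $\delta$ and $T$ are arbitrary, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reach}]
By the choice of $\Lambda$, the set $B_2\times[\Lambda/2,3\Lambda/2]$ is a compact subset of the cone in Lemma~\ref{lem:expand}. Hence, almost surely, there is $R_0(\omega)$ such that, for all $r\ge R_0(\omega)$,
$$u(\cdot,0)\ge\sigma\text{ on }B_r\quad\Longrightarrow\quad u\ge\sigma_+\text{ on }B_{2r}\times[\Lambda r/2,3\Lambda r/2].$$
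We apply this successively with $r=R,2R,4R,\dots$. With $t_k=(2^k-1)\Lambda R/2$, we obtain $u\ge\sigma_+$ on $B_{2^kR}\times[t_k,t_{k+1}]$ for all $k\ge1$. If $t\ge\Lambda(R+|x|)$, then $t\in[t_k,t_{k+1}]$ for some $k\ge1$, and $|x|\le t/\Lambda\le2^kR$.
\end{proof}

\section{The time constants}\label{sec:time}

For an integer $R\geq1$, let $E$ be the event that the solution with initial datum $\sigma\1_{B_R}$ satisfies \eqref{reach}. By Theorem~\ref{thm:reach} we can fix $R$, once and for all, so that $\P[E]>0$. We call the points of $E(\omega)$ \emph{good}. If $y$ is good and $u(\cdot,s)\ge\sigma$ on $B(y,R)$, then
\begin{equation}\label{good}
u(z,s+t)\ge\sigma_+\quad\text{whenever}\quad t\ge\Lambda(R+|z-y|).
\end{equation}

For rational $b\in[0,\sigma)$, let $U^{b,x}$ be the solution with initial datum $\max\{b,\sigma\1_{B(x,R)}\}$. It describes a flame lit at $x$ in a gas of temperature $b$. Since $f\geq0$, we have $U^{b,x}\ge b$. The passage time is
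$$T_b(x,y)=\min\{t\ge0:U^{b,x}(\cdot,t)\ge\sigma\text{ on }B(y,R)\},$$
with the value $+\infty$ if there is no such $t$. At a finite time $T_b(x,y)$, the solution $U^{b,x}$ lies above the initial datum of $U^{b,y}$. Therefore
\begin{equation}\label{sub}
T_b(x,z)\le T_b(x,y)+T_b(y,z).
\end{equation}
If $x$ is good, then \eqref{good} and the comparison principle give
\begin{equation}\label{lin}
T_b(x,y)\le\Lambda(2R+|x-y|)
\end{equation}
and
\begin{equation}\label{mono}
U^{b,x}(\cdot,t+s)\ge U^{b,x}(\cdot,t)\quad\text{for }t\ge0\text{ and }s\ge2\Lambda R.
\end{equation}
By \eqref{sub} and \eqref{lin}, if $x,x',y,y'$ are all good, then
\begin{equation}\label{lip}
|T_b(x,y)-T_b(x',y')|\le\Lambda(4R+|x-x'|+|y-y'|).
\end{equation}

\begin{thm}\label{thm:time}
For each rational $b\in[0,\sigma)$ there is a deterministic, convex, $\Lambda$-Lipschitz function $q_b\geq0$, positively homogeneous of degree one, such that, almost surely,
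\begin{equation}\label{time}
\sup\big\{|T_b(x,y)-q_b(y-x)|:x,y\in B_r\text{ good}\big\}=o(r)\quad\text{as }r\to\infty.
\end{equation}
The function $q_b$ is nonincreasing in $b$ and vanishes identically for $b>\theta$. The set $\W=\{q_0\le1\}$ satisfies $B(\bar V,c_*)\subset\W\subset B_M$.
\end{thm}

\begin{proof}
\emph{Step 1: A limit along a random sequence.} Fix $v\in\Q^N$. For almost every $\omega\in E$ there are infinitely many integers $0<n_1<n_2<\cdots$ such that $n_kv$ is good. The first return map $S\omega=\tau_{n_1(\omega)v}\omega$ preserves the restriction of $\P$ to $E$, and Kac's formula gives $\int_En_1\,d\P\le1$ (see \cite{Kr}).

The variables $Z_k=T_b(0,n_kv)$ satisfy $0\le Z_{k+l}\le Z_k+Z_l\circ S^k$, and $Z_1$ is integrable on $E$ by \eqref{lin}. By the theorems of Kingman and Birkhoff, $Z_k/k$ and $n_k/k$ have finite limits almost everywhere on $E$, and the second limit is at least $1$. Hence $n_{k+1}/n_k\to1$ and $Z_k/n_k$ has a limit $q(v,\omega)$.

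Let $E'\subset E$ be the set where this holds for all rational $v$. In view of \eqref{lip}, for $\omega\in E'$,
\begin{equation}\label{ray}
T_b(x,y_r)/r\to q(v,\omega)\quad\text{if $x$ and $y_r$ are good and }y_r/r\to v.
\end{equation}

\emph{Step 2: The limit is deterministic.} By \eqref{ray}, $q(v,\tau_x\omega)=q(v,\omega)$ whenever $\omega$ and $\tau_x\omega$ both lie in $E'$. By \eqref{gaps}, almost every $\omega$ has a translate in any given set of positive probability. So, for any number $a$, the subsets $\{q(v,\cdot)<a\}$ and $\{q(v,\cdot)>a\}$ of $E'$ cannot both have positive probability. After removing a null set from $E'$, $q(v,\cdot)$ is therefore a constant $q_b(v)$.

By \eqref{lip} and \eqref{ray}, $q_b$ extends to a $\Lambda$-Lipschitz, positively homogeneous function on $\R^N$. Approximating by rational vectors and using \eqref{lip} again, we find that, on $E'$,
\begin{equation}\label{time0}
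\sup\big\{|T_b(0,y)-q_b(y)|:y\in B_r\text{ good}\big\}=o(r).
\end{equation}

\emph{Step 3: Uniformity in the starting point.} By Egorov's theorem, \eqref{time0} is uniform on some $E''\subset E'$ with $\P[E'']>0$. Almost surely, by \eqref{gaps}, each $x\in B_r$ is within $o(r)$ of a point $x'\in E''(\omega)$. For good $y\in B_r$ we then have $T_b(x',y)=q_b(y-x')+o(r)$, uniformly in $x'$ and $y$. Now \eqref{lip} gives \eqref{time}. Applying \eqref{sub} to good points near $0$, $rv$ and $r(v+v')$ shows that $q_b$ is subadditive, hence convex.

\emph{Step 4: The bounds.} Monotonicity in $b$ follows from the comparison principle. If $b>\theta$, comparison with $\dot z=f_0(z)$ shows that $T_b$ is bounded, so $q_b=0$. Comparing $U^{0,x}$ with $0$ in \eqref{loc} gives
\begin{equation}\label{tail}
U^{0,x}(y,t)\le2Ne^{Mt+R-|y-x|},
\end{equation}
and hence $q_0(v)\ge|v|/M$.

Finally, let $|v-\bar V|<c_*$ and $t>0$, and fix a good $x$. By \eqref{good}, $U^{0,x}(\cdot,2\Lambda r)\ge\sigma$ on $B_r$ for large $r$. If $y_r$ is good and $y_r/r\to tv$, then Lemma~\ref{lem:expand} gives $T_0(x,y_r)\le(2\Lambda+t)r$ for large $r$. Thus $tq_0(v)\le2\Lambda+t$. Letting $t\to\infty$, we get $q_0(v)\le1$.
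\end{proof}

\section{Homogenization}\label{sec:hom}

Theorems~\ref{thm:shape} and \ref{thm:hom} are consequences of the following description of the flames lit at good points.

\begin{thm}\label{thm:seed}
There is a set $\Omega_0$ of full probability on which \eqref{gaps} holds for $E$ and the following is true. If $\ep_n\to0$, $t_n\to t>0$, and $x_n$ are good points with $\ep_nx_n\to y_0$, then
$$U^{0,x_n}(\cdot/\ep_n,t_n/\ep_n)\to\1_{y_0+t\W}$$
in $L^1(\R^N)$ and locally uniformly in $y_0+t\Int\W$.
\end{thm}

We first derive the two main results from it.

\begin{proof}[Proof of Theorem~\ref{thm:shape}]
Fix a good point $x_*$ and write $U=U^{0,x_*}$. Since $0\in\Int\W$, Theorem~\ref{thm:seed} shows that $U(\cdot,t)\to1$ locally uniformly. If $u(\cdot,0)\ge s$ on a large enough ball, then \eqref{up} gives $u(\cdot,C_1)\ge U(\cdot,0)$, and (i) follows.

Let $u$ be as in (ii). Then $u(\cdot,t_1)\ge U(\cdot,0)$ for some $t_1$. We claim that also $u(\cdot,t_0)\le U(\cdot,t_2)$ for some $t_0$ and $t_2$. Given this, $u$ lies between two time shifts of $U$ for large times, and (ii) follows from Theorem~\ref{thm:seed}.

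To prove the claim we use Aronson's bounds \cite{Ar}. For $0<t\le1$, the fundamental solution $\Gamma$ of $\partial_t+V\cdot D-\Delta$ satisfies
$$C^{-1}t^{-N/2}e^{-C|x-y|^2/t}\le\Gamma(t,x,y)\le Ct^{-N/2}e^{-|x-y|^2/(Ct)}.$$
For large $t$ we have $U(\cdot,t-1)\ge\sigma$ on $B(x_*,R)$. Since $f\geq0$, it follows that $U(x,t)\ge ce^{-C|x|^2}$, with constants independent of $t$. Since $f\le Lu$ and $u(\cdot,0)$ has compact support, $u(x,t_0)\le Ce^{-|x|^2/(Ct_0)}$ for large $|x|$ and all $t_0\le1$. We can thus fix a small $t_0>0$ and a radius $\rho$ such that $u(\cdot,t_0)\le U(\cdot,t)$ outside $B_\rho$ for all large $t$. By the strong maximum principle, $\max_{B_\rho}u(\cdot,t_0)<1$. The inequality therefore holds on $B_\rho$ as well when $t$ is large.
\end{proof}

The next proof approximates a half-space by a large copy of $\W$, as in \cite{LZ}.

\begin{proof}[Proof of Theorem~\ref{thm:hom}]
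Let $\ep_n\to0$. Given $y_0\in A$, choose good points $x_n$ with $\ep_nx_n\to y_0$. By \eqref{up} and comparison,
$$u^{\ep_n}(x,t)\ge U^{0,x_n}(x/\ep_n,t/\ep_n-C_1)$$
for large $n$. Hence $u^{\ep_n}(\cdot,t)\to1$ locally uniformly in $y_0+t\Int\W$. Since $A$ is open, these sets cover $A+t\W$.

The boundary of the convex set $A+t\W$ has measure zero. Any point outside its closure has a compact neighborhood $K$ such that, for some regular $e$, some $\alpha\in\R$ and some $\delta>0$,
$$A\subset\{x\cdot e<\alpha\}\quad\text{and}\quad K\subset\{x\cdot e>\alpha+\delta+th(e)\}.$$
It remains to show that $u^{\ep_n}(\cdot,t)\to0$ in $L^1(K)$.

Let $z\in\partial\W$ be a point at which $e$ is the only outer normal. As $\mu\to\infty$, the open sets $(\alpha+\delta)e+\mu(\Int\W-z)$ increase to $\{x\cdot e<\alpha+\delta\}$. One of them therefore contains the compact set
$$A'=\{y\in\overline A:\dist(y,K)\le Mt+1\}.$$
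Write that set as $y_0+\mu\Int\W$, and choose good points $x_n$ with $\ep_nx_n\to y_0$. By Theorem~\ref{thm:seed}, $U^{0,x_n}(\cdot/\ep_n,\mu/\ep_n)\ge s$ on $A'$ for large $n$. Then \eqref{loc} gives
$$u^{\ep_n}(x,t)\le U^{0,x_n}(x/\ep_n,(\mu+t)/\ep_n)+2Ne^{-1/\ep_n}\quad\text{for }x\in K.$$
On $y_0+(\mu+t)\W$ we have $x\cdot e\le\alpha+\delta+th(e)$, so this set does not meet $K$. A last application of Theorem~\ref{thm:seed} completes the proof.
\end{proof}

It remains to prove Theorem~\ref{thm:seed}. The main point is the next lemma. It states that warm gas of positive density can lie ahead of the front only in directions in which warming does not change the time constant.

\begin{lem}\label{lem:preheat}
Almost surely the following holds. Let $0\le b<b'<\sigma$ be rational and $\gamma>0$. Let $r_n\to\infty$, and let $x_n$ be good points with $x_n/r_n\to y_0$. Suppose that $S_n$ are measurable sets with
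$$U^{b,x_n}(r_nx,r_n)\ge b'+\gamma\quad\text{for }x\in S_n,$$
and that $\1_{S_n}\rightharpoonup\chi$ weakly-$*$. Then
$$\chi(x)\,(q_b-q_{b'})(x-y_0)=0\quad\text{for a.e. $x$ with }q_b(x-y_0)>1.$$
\end{lem}

\begin{proof}
Write $u_n=U^{b,x_n}$. Fix a smooth $\varphi\ge0$ whose support $K$ is a compact subset of $\{q_b(\cdot-y_0)>1\}$, and $\kappa>0$ such that $q_b(\cdot-y_0)\ge1+4\kappa$ on $K$. Fix also $v\in\Q^N\cap B_1$ and a rational $\delta\in(0,1)$.

\emph{Step 1: The arrival time.} The function
$$\mathcal T_n(y)=\inf\{T_b(x_n,z)+\Lambda|z-y|:z\text{ good}\}$$
is $\Lambda$-Lipschitz. By \eqref{sub} and \eqref{lin},
\begin{equation}\label{ext}
|\mathcal T_n(z)-T_b(x_n,z)|\le2\Lambda R\quad\text{for good }z.
\end{equation}
Hence, by \eqref{time} and \eqref{gaps},
\begin{equation}\label{arr}
r_n^{-1}\mathcal T_n(r_n\,\cdot)\to q_b(\cdot-y_0)\quad\text{locally uniformly}.
\end{equation}

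\emph{Step 2: Typical points.} Given an integer $\ell$, call $y$ \emph{typical} if there are good points $z\in B(y,\delta\ell)$ and $z'\in B(y+\ell v,\delta\ell)$ such that
$$T_b(z,z')\le\ell(q_b(v)+\delta)\quad\text{and}\quad T_{b'}(z,z')\le\ell(q_{b'}(v)+\delta).$$
By \eqref{time} and \eqref{gaps}, almost surely the origin is typical for all large $\ell$. We fix a deterministic $\ell\ge R/\delta$ for which the origin is typical with probability at least $1-\delta$. Let $\mathcal B$ be the set of points which are not typical. Its indicator is stationary, so \eqref{erg} gives
\begin{equation}\label{bad}
\limsup_{n\to\infty}\int\varphi(x)\1_{\mathcal B}(r_nx)\,dx\le\delta\int\varphi.
\end{equation}
There are only countably many choices of $(b,b',v,\delta)$, so one null set serves for all of them.

\emph{Step 3: Warm points.} By \eqref{energy} there is $s_n\in[(1+\kappa)r_n,(1+2\kappa)r_n]$ such that
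$$\int_{r_n(K+B_1)}|Du_n(y,s_n)|^2dy=O(r_n^{N-1}).$$
Let $\rho$ be a large radius, depending on $\ell$ but not on $n$, to be chosen in Step 4. Let $\mathcal H_n$ be the set of $y$ such that $u_n(\cdot,s_n)\ge b'$ on $B(y,\rho)$.

By \eqref{mono}, $u_n(\cdot,s_n)\ge b'+\gamma$ on $r_nS_n$ for large $n$. If $y\in r_nS_n\setminus\mathcal H_n$, then $u_n(\cdot,s_n)$ oscillates by at least $\gamma$ on $B(y,\rho)$. The gradient bound \eqref{reg} and Poincar\'e's inequality then give
$$\int_{B(y,\rho)}|Du_n(\cdot,s_n)|^2\ge c(\rho,\gamma)>0.$$
By Fubini's theorem, such points $y$ occupy a volume $O(r_n^{N-1})$ in $r_nK$. Therefore
\begin{equation}\label{warm}
\liminf_{n\to\infty}\int\varphi(x)\1_{\mathcal H_n}(r_nx)\,dx\ge\int\varphi\chi.
\end{equation}

\emph{Step 4: The increments of the arrival time.} Let $n$ be large, and let $y\in r_nK$ be typical, with $z$ and $z'$ as in Step 2. We always have
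$$T_b(x_n,z')\le T_b(x_n,z)+T_b(z,z').$$
We claim that, if also $y\in\mathcal H_n$, then
\begin{equation}\label{gain}
T_b(x_n,z')\le T_b(x_n,z)+T_{b'}(z,z')+2\Lambda R.
\end{equation}

Indeed, by \eqref{time} the time $s=T_b(x_n,z)$ is at least $(1+3\kappa)r_n\ge s_n+2\Lambda R$. By \eqref{mono}, $u_n(\cdot,s)\ge b'$ on $B(y,\rho)$. Since also $u_n(\cdot,s)\ge\sigma$ on $B(z,R)$, we have $u_n(\cdot,s)\ge U^{b',z}(\cdot,0)$ on $B(y,\rho)$. Put $t=T_{b'}(z,z')+2\Lambda R$, so that $t\le\Lambda(4R+3\ell)$ by \eqref{lin}. Because $z'$ is good, $U^{b',z}(\cdot,t)\ge\sigma_+$ on $B(z',R)$. Now \eqref{loc} gives
$$u_n(\cdot,s+t)\ge\sigma_+-2Ne^{M\Lambda(4R+3\ell)+2\ell+R-\rho}\quad\text{on }B(z',R).$$
We choose $\rho$ so that the right-hand side is at least $\sigma$, and \eqref{gain} follows.

At typical points we use these two inequalities together with \eqref{ext}. At the other points we use the Lipschitz bound on $\mathcal T_n$. For every $y\in r_nK$ this yields
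\begin{equation}\label{incr}
\frac{\mathcal T_n(y+\ell v)-\mathcal T_n(y)}\ell\le q_b(v)-(q_b-q_{b'})(v)\1_{\mathcal H_n}(y)+C\delta+\Lambda\1_{\mathcal B}(y),
\end{equation}
with $C$ depending only on $\Lambda$.

\emph{Step 5: Conclusion.} Set $y=r_nx$ in \eqref{incr}, multiply by $\varphi(x)$ and integrate. The left-hand side equals
$$\int\frac{\varphi(x-\ell v/r_n)-\varphi(x)}{\ell/r_n}\,\frac{\mathcal T_n(r_nx)}{r_n}\,dx,$$
which, by \eqref{arr}, tends to $\int\varphi(x)\,v\cdot Dq_b(x-y_0)\,dx$. On the right-hand side we use \eqref{bad}, \eqref{warm} and $q_b\ge q_{b'}$, and then let $\delta\to0$. Since $\varphi$ is arbitrary, for a.e.\ $x$ with $q_b(x-y_0)>1$ we obtain
$$v\cdot Dq_b(x-y_0)\le q_b(v)-\chi(x)(q_b-q_{b'})(v).$$
This holds for all $v\in\Q^N\cap B_1$ at once, hence, by continuity and homogeneity, for all $v\in\R^N$. We take $v=x-y_0$. The left-hand side is then $q_b(x-y_0)$ by Euler's identity, and the lemma follows.
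\end{proof}

The next lemma is the only place where \eqref{a5} is used. It shows that the warming produced by a flame persists over a warmer background.

\begin{lem}\label{lem:add}
For rational $b\in[0,\theta]$ we have $U^{b,x}\ge b+(1-b/\sigma)U^{0,x}$.
\end{lem}

\begin{proof}
We may assume that $b>0$. Write $\alpha=1-b/\sigma$, $U=U^{0,x}$, $v=b+\alpha U$ and $z=v-U^{b,x}$. Then $z(\cdot,0)=0$. Where $z>0$ we have $v>U^{b,x}\ge U$. This forces $U<\sigma$ and $\sigma-v=\alpha(\sigma-U)>0$, so \eqref{a5} gives $\alpha f(\cdot,U)\le f(\cdot,v)$. Thus, on $\{z>0\}$,
$$z_t+V\cdot Dz-\Delta z=\alpha f(\cdot,U)-f(\cdot,U^{b,x})\le Lz.$$
Since $z$ is bounded, the maximum principle gives $z\le0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:seed}]
Let $\Omega_0$ be the set where \eqref{gaps} holds for $E$, \eqref{time} holds for all $b$, and Lemma~\ref{lem:preheat} applies. Put $r_n=t_n/\ep_n$. After a dilation it suffices to show that, if $x_n/r_n\to y_0$, then $U_n=U^{0,x_n}(r_n\,\cdot,r_n)$ converges to $\1_{y_0+\W}$ in the stated senses.

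\emph{Behind the front.} Let $x$ range over a compact set on which $q_0(x-y_0)\le1-3\kappa$, with $\kappa>0$. There is a good $y$ with $|y-r_nx|=o(r_n)$, and $T_0(x_n,y)\le(1-2\kappa)r_n$ for large $n$ by \eqref{time}. By \eqref{good}, $U^{0,x_n}\ge\sigma$ on $B(r_nx,\kappa r_n/(2\Lambda))$ at all times after $(1-\kappa)r_n$. Now \eqref{up} gives $U_n(x)\to1$ uniformly.

\emph{Ahead of the front.} Fix $\delta\in(0,\sigma)$ and let $S_n=\{U_n\ge\delta\}$. Let $\chi$ be the weak-$*$ limit of $\1_{S_n}$ along a subsequence, and set
$$Z=\{x:\chi(x)>0,\ q_0(x-y_0)>1\}.$$
Choose a rational $d>0$ with $2d\le(1-\theta/\sigma)\delta$. Then $\theta+d<\sigma$. For each integer $j\ge0$ with $jd\le\theta$, Lemma~\ref{lem:add} gives
$$U^{jd,x_n}(r_nx,r_n)\ge(j+2)d\quad\text{for }x\in S_n.$$

Suppose that $q_{jd}(x-y_0)=q_0(x-y_0)$ for a.e.\ $x\in Z$, which is trivial for $j=0$. Lemma~\ref{lem:preheat}, with $b=jd$, $b'=(j+1)d$ and $\gamma=d$, gives the same equality for $j+1$. By induction it holds for the first $j$ with $jd>\theta$. For this $j$ we have $q_{jd}=0$, whereas $q_0(\cdot-y_0)>1$ on $Z$. Hence $|Z|=0$.

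Since $\delta$ and the subsequence are arbitrary, $U_n\to0$ locally in measure outside $y_0+\W$. Together with $|\partial\W|=0$ and the tail bound \eqref{tail}, this proves the convergence in $L^1(\R^N)$.
\end{proof}

\section{Enhancement of the speed}\label{sec:enh}

In this section $f=f_0$ and $\theta>0$. The inclusion $B(\bar V,c_*)\subset\W$ came from bounding the right-hand side of \eqref{id} by $-|DG(w)|$. We now keep the square that was discarded there. If there is no enhancement, this square vanishes on average, so the flame looks like a planar laminar front as it passes most points. The equation allows this only if $V\cdot e$ is constant.

\begin{proof}[Proof of Theorem~\ref{thm:enh}]
Put $\lambda=c_*+\bar V\cdot e>0$. Theorem~\ref{thm:shape} gives $h(e)\ge\lambda$. If $V\cdot e\equiv\bar V\cdot e$, then $\phi(x\cdot e-\lambda t-k)$ solves \eqref{eq}, and for large $k$ it lies above a given $U^{0,x_*}$. Hence $h(e)\le\lambda$.

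Conversely, suppose that $h(e)=\lambda$. Then $\bar V+c_*e$ lies on the boundary of both $\W$ and the ball $B(\bar V,c_*)\subset\W$, so $e$ is regular. Let $u$ solve \eqref{eq} with initial datum $\sigma\1_{\{x\cdot e<0\}}$, and let $w=1-u$. By Theorem~\ref{thm:hom}, for each $t>0$ and as $r\to\infty$,
\begin{equation}\label{plane}
w(r\,\cdot,rt)\to\1_{\{x\cdot e>\lambda t\}}\quad\text{in }L^1_{\rm loc}.
\end{equation}

\emph{Step 1: The square vanishes on average.} For $t>0$ we have $0<u<1$, so $\zeta=\phi^{-1}(u)$ is well defined. With $p$ and $g$ as in the proof of Lemma~\ref{lem:BD}, set
$$\Xi=D\zeta-e=-\frac{Du+p(u)e}{p(u)}\quad\text{and}\quad\mathcal D=g(u)f_0(u)|\Xi|^2.$$
Take $\Phi(w)=\int_0^wg(1-s)\,ds$, which is of class $C^2$ on $(0,1)$. Then $\Phi'=g$, $\Phi''=gf_0/p^2$ and $G'=2gf_0/p$, with the right-hand sides evaluated at $u=1-w$. By \eqref{gid}, $G(1)=c_*\Phi(1)$. Completing the square in \eqref{id} gives
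$$\partial_t\Phi(w)+\dv\big(V\Phi(w)+eG(w)\big)-\Delta\Phi(w)=-\mathcal D.$$

Let $\psi\geq0$ be smooth with compact support in $\R^N\times(0,\infty)$, and test this identity with $r^{-N}\psi(x/r,t/r)$. By \eqref{plane} and \eqref{erg}, almost surely,
$$r^{-N}\iint\psi\Big(\frac xr,\frac tr\Big)\mathcal D\to\Phi(1)\iint_{\{x\cdot e>\lambda t\}}\big(\psi_t+(\bar V+c_*e)\cdot D\psi\big)=0.$$
The last integral vanishes because $(\bar V+c_*e)\cdot e=\lambda$. Thus, for every $k>0$,
\begin{equation}\label{defect}
\int_{r/2}^{3r}\int_{B_{kr}}\mathcal D\,dx\,dt=o(r^N).
\end{equation}

\emph{Step 2: The flow is constant in the direction $e$.} Let $K$ be a closed ball in $\{\lambda<x\cdot e<2\lambda\}$. By \eqref{plane}, all $y\in rK$ outside a set of measure $o(r^N)$ satisfy $u(y,r)<\sigma<u(y,2r)$. For such $y$, choose $t_y\in(r,2r)$ with $u(y,t_y)=\sigma$. By \eqref{reg} there is a deterministic $\eta\in(0,1)$ such that $u$ stays in a fixed compact subinterval of $(\theta,1)$ on
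$$Q_y=B(y,\eta)\times[t_y-\eta,t_y+\eta].$$
On $Q_y$ we therefore have $|\Xi|^2\le C\mathcal D$, and both $D\zeta$ and $(\phi''/\phi')(\zeta)$ are bounded.

Substituting $u=\phi(\zeta)$ in \eqref{eq} and using \eqref{wave}, we find
$$V\cdot e+c_*=-\zeta_t+\dv\Xi-V\cdot\Xi+\frac{\phi''}{\phi'}(\zeta)\,(D\zeta+e)\cdot\Xi.$$
Let $\alpha$ be smooth with compact support in $\Int B_\eta$, and let $\beta$ be smooth with compact support in $(-\eta,\eta)$ and $\int\beta=1$. We multiply the last identity by $\partial_i\alpha(x-y)\beta(t-t_y)$ and integrate. The constant $c_*$ contributes nothing. Since $\int\beta'=0$, the term $-\zeta_t$ contributes
$$-\iint\partial_i\zeta\,\alpha\,\beta'=-\iint\Xi_i\,\alpha\,\beta'.$$
After one integration by parts in $\dv\Xi$, every term on the right is bounded by $C\iint_{Q_y}|\Xi|$. Hence the bounded stationary function
$$F(y)=\int(V\cdot e)(x)\,\partial_i\alpha(x-y)\,dx$$
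satisfies, at these points $y$,
$$F(y)^2\le C\int_{r/2}^{3r}\int_{B(y,1)}\mathcal D\,dx\,dt.$$

Integrating in $y$ and using \eqref{defect}, we get $\int_{rK}F^2=o(r^N)$. By \eqref{erg}, $\E[F^2]=0$. Let $i$ vary, and let $\alpha$ run through a countable dense family. It follows that $V\cdot e$ is almost surely constant on $B_\eta$, and hence, by stationarity, on $\R^N$. By \eqref{erg}, the constant is $\bar V\cdot e$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ar} D. G. Aronson, Non-negative solutions of linear parabolic equations, \emph{Ann. Scuola Norm. Sup. Pisa} 22 (1968), 607--694.
\bibitem{AW} D. G. Aronson and H. F. Weinberger, Multidimensional nonlinear diffusion arising in population genetics, \emph{Adv. Math.} 30 (1978), 33--76.
\bibitem{BD} R. D. Benguria and M. C. Depassier, Variational characterization of the speed of propagation of fronts for the nonlinear diffusion equation, \emph{Comm. Math. Phys.} 175 (1996), 221--227.
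\bibitem{BH} H. Berestycki and F. Hamel, Front propagation in periodic excitable media, \emph{Comm. Pure Appl. Math.} 55 (2002), 949--1032.
\bibitem{BHN} H. Berestycki, F. Hamel and N. Nadirashvili, The speed of propagation for KPP type problems. I: Periodic framework, \emph{J. Eur. Math. Soc.} 7 (2005), 173--213.
\bibitem{BN} H. Berestycki and L. Nirenberg, Travelling fronts in cylinders, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 9 (1992), 497--572.
\bibitem{CS} P. Cardaliaguet and P. E. Souganidis, Homogenization and enhancement of the $G$-equation in random environments, \emph{Comm. Pure Appl. Math.} 66 (2013), 1582--1628; arXiv:1110.1760.
\bibitem{CKOR} P. Constantin, A. Kiselev, A. Oberman and L. Ryzhik, Bulk burning rate in passive-reactive diffusion, \emph{Arch. Ration. Mech. Anal.} 154 (2000), 53--91.
\bibitem{CKR} P. Constantin, A. Kiselev and L. Ryzhik, Quenching of flames by fluid advection, \emph{Comm. Pure Appl. Math.} 54 (2001), 1320--1342.
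\bibitem{DX} W. Ding and L. Xu, Bistable pulsating waves with periodic advection: homogenization and sharp speed asymptotics, arXiv:2609.39444.
\bibitem{GM} O. Garet and R. Marchand, Asymptotic shape for the chemical distance and first-passage percolation on the infinite Bernoulli cluster, \emph{ESAIM Probab. Stat.} 8 (2004), 169--199.
\bibitem{GF} J. G\"artner and M. I. Freidlin, On the propagation of concentration waves in periodic and random media, \emph{Soviet Math. Dokl.} 20 (1979), 1282--1286.
\bibitem{HPS} S. Heinze, G. Papanicolaou and A. Stevens, Variational principles for propagation speeds in inhomogeneous media, \emph{SIAM J. Appl. Math.} 62 (2001), 129--148.
\bibitem{JKO} V. V. Jikov, S. M. Kozlov and O. A. Oleinik, \emph{Homogenization of Differential Operators and Integral Functionals}, Springer, 1994.
\bibitem{KR} A. Kiselev and L. Ryzhik, Enhancement of the traveling front speeds in reaction-diffusion equations with advection, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 18 (2001), 309--358.
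\bibitem{Kr} U. Krengel, \emph{Ergodic Theorems}, de Gruyter, 1985.
\bibitem{LZ} J. Lin and A. Zlato\v s, Stochastic homogenization for reaction-diffusion equations, \emph{Arch. Ration. Mech. Anal.} 232 (2019), 813--871.
\bibitem{LS} P.-L. Lions and P. E. Souganidis, Homogenization of ``viscous'' Hamilton-Jacobi equations in stationary ergodic media, \emph{Comm. Partial Differential Equations} 30 (2005), 335--375.
\bibitem{NR} J. Nolen and L. Ryzhik, Traveling waves in a one-dimensional heterogeneous medium, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 26 (2009), 1021--1047.
\bibitem{NX} J. Nolen and J. Xin, Asymptotic spreading of KPP reactive fronts in incompressible space-time random flows, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 26 (2009), 815--839.
\bibitem{Ro} L. Rossi, The Freidlin-G\"artner formula for general reaction terms, \emph{Adv. Math.} 317 (2017), 267--298.
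\bibitem{X1} J. Xin, Existence of planar flame fronts in convective-diffusive periodic media, \emph{Arch. Ration. Mech. Anal.} 121 (1992), 205--233.
\bibitem{X2} J. Xin, \emph{An Introduction to Fronts in Random Media}, Springer, 2009.
\bibitem{XYR} J. Xin, Y. Yu and P. Ronney, Lagrangian, game theoretic and PDE methods for averaging G-equations in turbulent combustion: existence and beyond, \emph{Bull. Amer. Math. Soc.} 61 (2024); arXiv:2401.14575.
\bibitem{ZZ} Y. P. Zhang and A. Zlato\v s, Long time dynamics for combustion in random media, \emph{Arch. Ration. Mech. Anal.} 243 (2022), 33--94.
\bibitem{Z1} A. Zlato\v s, Generalized traveling waves in disordered media: existence, uniqueness, and stability, \emph{Arch. Ration. Mech. Anal.} 208 (2013), 447--480.
\bibitem{Z2} A. Zlato\v s, Propagation of reactions in inhomogeneous media, \emph{Comm. Pure Appl. Math.} 70 (2017), 884--949.
\end{thebibliography}

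\end{document}
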